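\documentclass[a4paper,12pt]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\let\ve\varepsilon
\let\vp\varphi
\let\vt\vartheta
\let\vr\varrho
\let\ol\overline
\let\pt\partial
\let\ls\lesssim
\let\bd\mathbf
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}

\title{Asymptotic stability of solitary waves for a generalized derivative nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $1<\sigma<2$, the solitary waves of $i\pt_tu+\pt_x^2u+i|u|^{2\sigma}\pt_xu=0$ are orbitally stable when their normalized speed is below a borderline value. We prove that they are asymptotically stable in the energy space for all but countably many of these speeds. No spectral hypothesis and no Fermi golden rule is assumed.
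\end{abstract}

\section{Introduction}

We study solutions of the generalized derivative nonlinear Schr\"odinger equation
\begin{equation}\label{gDNLS}
i\pt_tu+\pt_x^2u+i|u|^{2\sigma}\pt_xu=0,\quad (t,x)\in\R\times\R,
\end{equation}
near its solitary waves. For $\sigma=1$ this is an integrable model of Alfv\'en waves. For $\sigma>1$ it is $L^2$-supercritical.

The solitary waves are $e^{i\omega_0t}\phi_\omega(x-\omega_1t)$, where $\omega=(\omega_0,\omega_1)$, $\omega_1^2<4\omega_0$, and
\begin{align*}
\phi_\omega(x)&=\vp_\omega(x)\exp i\Big(\frac{\omega_1x}2-\frac1{2\sigma+2}\int_0^x\vp_\omega^{2\sigma}\Big),\\
\vp_\omega(x)^{2\sigma}&=\frac{(\sigma+1)(4\omega_0-\omega_1^2)}{2\sqrt{\omega_0}\cosh(\sigma\sqrt{4\omega_0-\omega_1^2}\,x)-\omega_1}.
\end{align*}
Up to scaling they depend only on the normalized speed $s=\omega_1/(2\sqrt{\omega_0})\in(-1,1)$.

We write $(v,w)=\Re\int_\R v\ol w\,dx$. For $\sigma\ge1$, Hayashi and Ozawa \cite{HO} established local well-posedness of \eqref{gDNLS} in $H^1(\R)$. The flow conserves
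\[
E(u)=\frac12\|u'\|_{L^2}^2-\frac{(iu',|u|^{2\sigma}u)}{2\sigma+2},\quad
Q_0(u)=\frac12\|u\|_{L^2}^2,\quad Q_1(u)=\frac12(iu',u).
\]
Put $S_\omega=E+\omega_0Q_0+\omega_1Q_1$ and $d(\omega)=S_\omega(\phi_\omega)$. Then $S_\omega'(\phi_\omega)=0$, and $d''(\omega)$ is the Jacobian matrix of $\omega\mapsto(Q_0(\phi_\omega),Q_1(\phi_\omega))$.

\begin{definition}
The solitary wave $\phi_\omega$ is \emph{stable} if for each $\delta>0$ there is $\delta_0>0$ such that every solution with $\|u(0)-\phi_\omega\|_{H^1}<\delta_0$ exists for all $t\ge0$ and satisfies
\[
\sup_{t\ge0}\|e^{-i\gamma(t)}u(t,\cdot+y(t))-\phi_\omega\|_{H^1}<\delta
\]
for some real functions $\gamma,y$. It is \emph{asymptotically stable} if, in addition, $\gamma,y$ can be chosen $C^1$ and there is $\omega^+$ with $|\omega^+-\omega|<\delta$ such that, as $t\to\infty$, $(\dot\gamma,\dot y)\to\omega^+$ and
\[
e^{-i\gamma(t)}u(t,\cdot+y(t))\to\phi_{\omega^+}\quad\text{weakly in $H^1(\R)$ and locally uniformly.}
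\]
\end{definition}

For $\sigma=1$, stability is due to Guo and Wu \cite{GW} and to Colin and Ohta \cite{CO}. In that case inverse scattering describes the large-time behavior for generic weighted data \cite{JLPS}. For $\sigma>1$, Liu, Simpson and Sulem \cite{LSS} applied the theory of \cite{GSS}. They showed that all solitary waves are unstable if $\sigma\ge2$. For $1<\sigma<2$ they showed that $\det d''(\omega)$ has the sign of
\[
F_\sigma(s)=(\sigma-1)^2\Big[\int_0^\infty\!\frac{dy}{(\cosh y-s)^{1/\sigma}}\Big]^2-\Big[\int_0^\infty\!\frac{(s\cosh y-1)\,dy}{(\cosh y-s)^{1+1/\sigma}}\Big]^2,
\]
and that $\phi_\omega$ is stable if $F_\sigma(s)<0$ and unstable if $F_\sigma(s)>0$. They found numerically that $F_\sigma$ has a single zero $z_0$. Instability at the borderline $s=z_0$ was proved by Fukaya \cite{F} for $3/2\le\sigma<2$, and by Guo, Ning and Wu \cite{GNW} for $1<\sigma<2$; see also \cite{MTX}.

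These results do not say whether a perturbed stable wave settles down. We know of no asymptotic stability result for \eqref{gDNLS} with $\sigma>1$. The closest results concern one-dimensional Schr\"odinger equations without derivative. Martel \cite{M1,M2} treated cubic--quintic equations, and Cuccagna and Maeda \cite{CM2} treated even solutions for powers near the cubic one. In \cite{M2,CM2} the linearized operator has an internal mode, which is damped by a second-order Fermi golden rule that is checked by perturbation from the integrable case. Orders three and four are treated in \cite{CM3} under additional hypotheses.

Our result covers the whole range $1<\sigma<2$.

\begin{theorem}\label{mt}
Let $1<\sigma<2$. Then $F_\sigma$ has exactly one zero $z_0$ in $(-1,1)$. There is a countable, relatively closed set $\mathcal E_\sigma\subset(-1,z_0)$ such that $\phi_\omega$ is asymptotically stable whenever
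\[
\frac{\omega_1}{2\sqrt{\omega_0}}\in(-1,z_0)\setminus\mathcal E_\sigma.
\]
\end{theorem}

\begin{remark}
The waves with $s\ge z_0$ are unstable, so the theorem decides asymptotic stability for all but countably many $s$. We do not know whether $\mathcal E_\sigma$ can be taken empty. The perturbation needs no symmetry or decay. Convergence on the whole line is not to be expected, because for $\sigma<2$ there are solitary waves of arbitrarily small $H^1$ norm.
\end{remark}

We shall see that every stable wave has exactly one internal mode, and that its frequency tends to $0$ as $s\uparrow z_0$. Radiation damping, in the sense of \cite{Si,BP,SW}, thus occurs at arbitrarily high order, while the nonlinearity has only finite smoothness. The main idea is to use this lack of smoothness. The internal mode decays more slowly in $x$ than the solitary wave, so an excited wave vanishes at some points far out in its tails. Since $\sigma$ is not an integer, $|u|^{2\sigma}$ is singular at these points, and the singularity radiates at arbitrarily high harmonics. Hence, if the Taylor coefficients of the Fermi golden rule all vanish, the tails still produce damping.

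The rest of the proof adapts known methods. We use refined profiles \cite{CM1}, the virial estimate of Kowalczyk, Martel and Mu\~noz \cite{KMM,M1,M2}, and its combination with a smoothing estimate \cite{CM2}. In the spectral analysis, a gauge transformation decouples the linearized operator. We then use a Darboux transformation modeled on \cite{CGNT,M1}, and a positivity argument related to Perelman's treatment of embedded eigenvalues (see \cite{KS}).

Section \ref{sec:sc} formulates a sufficient condition for asymptotic stability and verifies it. Section \ref{sec:prf} derives Theorem \ref{mt} from it. Two computational lemmas are proved in the appendices.

\section{Sufficient condition for asymptotic stability}\label{sec:sc}

From now on $1<\sigma<2$ and $q=2\sigma+1$. By the scaling $u\mapsto\alpha^{1/2\sigma}u(\alpha^2t,\alpha x)$ we may take $\omega=(B^2,2b)$, where $b\in\R$, $B=\sqrt{1+b^2}$ and $s=b/B$. Set $u(t,x)=e^{iB^2t+ib(x-2bt)}v(t,x-2bt)$ and $S(v)=S_\omega(e^{ibx}v)$. Then \eqref{gDNLS} becomes
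\begin{equation}\label{veq}
i\pt_tv=S'(v)=-v''+v-N(v),\qquad N(v)=|v|^{2\sigma}(iv'-bv).
\end{equation}
The solitary wave is $v_0=\vp e^{-i\vt}$, where
\[
\vp^{2\sigma}=2(\sigma+1)U,\quad U=\frac1{B\cosh2\sigma x-b},\quad \vt(x)=\int_0^xU.
\]
We have $2\sigma\vt(\infty)=\arccos(-s)$. The map $S'$ commutes with the involution $Kv(x)=\ol{v(-x)}$, and $Kv_0=v_0$.

Let $L=S''(v_0)$. For a scalar function $f$ put $\vec f=(f,\ol f)$. Let $H$ be the self-adjoint operator on $L^2(\R,\C^2)$ defined by $H\vec f=\overrightarrow{Lf}$, and let $\langle\cdot,\cdot\rangle$ be the Hermitian product. Put
\[
J=\operatorname{diag}(1,-1),\qquad H_\tau=H-\tau J,\qquad\Theta=(\sigma+1)\vt.
\]
By \eqref{gauge} below, conjugation with $\operatorname{diag}(e^{i\Theta},e^{-i\Theta})$ turns $H$ into $-\pt_x^2+1$ plus an exponentially decaying real matrix potential. Two standard facts follow.

First, at each end of $\R$ the equation $H_\tau\bd f=0$ has a basis of solutions asymptotic to free solutions. Second, for real $\tau\ne\pm1$ and small $\alpha>0$, $H_\tau$ is Fredholm from $H^2$ to $L^2$ with the weight $\cosh\alpha x$. Its index is $0$ if $|\tau|<1$ and $-2$ if $|\tau|>1$, and its range is the annihilator of the bounded solutions.

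We write $f=O_\alpha$ if $f$ and all its derivatives are $O(e^{-\alpha|x|})$.

\begin{lemma}\label{spec}
$F_\sigma$ has exactly one zero $z_0$ in $(-1,1)$, and $F_\sigma(s)$ has the sign of $s-z_0$. For $s<z_0$ there is $\lambda=\lambda(b)\in(0,1)$ with the following properties.
\begin{enumerate}
\item $H_\tau\bd f=0$ has no nonzero $L^2$ solution for $\tau\in\R\setminus\{0,\pm\lambda\}$, and no nonzero bounded solution for $\tau=\pm1$. Moreover $\ker L$ is spanned by $iv_0$ and $v_0'$.
\item $\ker H_\lambda$ is spanned by $\bd e=(e_1,e_2)$, with $K\bd e=\bd e$ and $\langle J\bd e,\bd e\rangle=1$. For some $c\ne0$ and $\alpha>\sqrt{1-\lambda}$, we have $\bd e=(ce^{-\sqrt{1-\lambda}\,x},0)+O_\alpha$ on $x>0$.
\item $\lambda$ and $\bd e$ are real analytic in $b$, and $\lambda\to0$ as $s\uparrow z_0$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{sec:spec}.

Let $\zeta=|\zeta|e^{i\theta}\in\C$ denote the amplitude of the internal mode. For a function $F$ of $\zeta$, its $n$-th harmonic is
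\[
F^{[n]}(\zeta)=\frac1{2\pi}\int_0^{2\pi}F(e^{i\alpha}\zeta)e^{-in\alpha}\,d\alpha.
\]
The sufficient condition is the existence of an approximately periodic family whose error is comparable to one of its radiating components. To state it we fix $\omega^*=(B_*^2,2b_*)$, and take $S$, $H$, $\lambda$, $\bd e$ at $b=b_*$. We put $\mathcal C=(Q_0,Q_1,S)$ and, for $\omega$ near $\omega^*$,
\[
\beta_1=\omega_1-\omega_1^*,\qquad\beta_0=\omega_0-\omega_0^*-b_*\beta_1.
\]

\begin{proposition}\label{prof}
Let $s_*=b_*/B_*$ lie in $(-1,z_0)$, outside a countable closed subset. Then there are $a>0$, a family $\Phi_p$ defined for $p=(\omega,\zeta)$ near $p^*=(\omega^*,0)$, a smooth real function $\Lambda$ of $(\omega,|\zeta|^2)$ with $\Lambda(p^*)=\lambda$, and $\vr(p)=|\zeta|^{M(\omega)}$ with $M\ge2$ continuous, such that the following hold.
\begin{enumerate}
\item $p\mapsto e^{4a|x|}\Phi_p$ is $C^1$ into $W^{1,\infty}$, and $\Phi_{(\omega,0)}=e^{-ib_*x}\phi_\omega$. At $p^*$, $\pt_\zeta\Phi=e_1$ and $\pt_{\ol\zeta}\Phi=\ol{e_2}$.
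\item The error
\[
R_p=-i\Lambda\pt_\theta\Phi_p-S'(\Phi_p)-\beta_0\Phi_p-i\beta_1\Phi_p'
\]
satisfies $\|e^{4a|x|}R_p\|_{W^{1,\infty}}\ls\vr$, and $p\mapsto e^{4a|x|}R_p$ is $C^1$ into $L^\infty$.
\item There are an integer $n>1/\lambda$ and bounded solutions $\bd g_\pm$ of $H_{n\lambda}\bd g=0$ such that $\sum_\pm|\langle\vec R^{[n]},\bd g_\pm\rangle|\gtrsim\vr$.
\item $\mathcal C(\Phi_p)=\widehat{\mathcal C}(\omega,|\zeta|^2)+O(\vr)$, where $\widehat{\mathcal C}$ is a $C^1$ diffeomorphism near $(\omega^*,0)\in\R^3$.
\end{enumerate}
\end{proposition}

For (iii) we need the following lemma, which is proved in Appendix \ref{sec:rad}.

\begin{lemma}\label{rad}
Let $c_0,c_*\in\C\setminus\{0\}$, $0<\kappa<1$ and $q/(1-\kappa)\notin\mathbb N$. Put $v_\infty(\theta,X)=c_0e^{-X}+c_*e^{i\theta}e^{-\kappa X}$. Then there are real numbers $\theta_0$, $X_0$ and $C_0\ne0$ such that, as the integer $\ell\to+\infty$ with real $\xi=O(\sqrt\ell)$,
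\[
\int_\R\Big(\frac1{2\pi}\int_0^{2\pi}\!N(v_\infty)e^{-i\ell\theta}d\theta\Big)e^{-i\xi X}dX
=-iC_0\frac{c_0}{|c_0|}\,\ell^{-2\sigma-2}\big(e^{-i\ell\theta_0-i\xi X_0}+o(1)\big).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prof}]
In Steps 1--4 we work with \eqref{veq} for $b$ near $b_*$, and all bounds are uniform in $b$. The constant $a>0$ is decreased finitely many times. For $n\lambda<1$ put $\kappa_n=\sqrt{1-n\lambda}$.

We first discard those $b_*$ for which
\begin{equation}\label{res}
n\lambda=1,\quad\text{or}\quad\frac{qm}{1-\kappa_n}\in\mathbb N,\quad\text{or}\quad\frac{1-\kappa_n}m=\frac{1-\kappa_{n'}}{m'}\ \text{ with }(n,m)\ne(n',m'),
\end{equation}
for some positive integers $n,n',m,m'$. None of these relations holds identically in $\lambda$. By Lemma \ref{spec} (iii), only countably many $b_*$ are discarded.

\medskip
\emph{Step 1: Taylor expansion.} We solve $\mathcal P(v):=-i\Lambda\pt_\theta v-S'(v)=0$ order by order, with
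\[
v=\sum\zeta^j\ol\zeta^kv_{jk},\quad\Lambda=\lambda+\sum_{l\ge1}\lambda_l|\zeta|^{2l},\quad v_{00}=v_0,\quad Kv_{jk}=v_{jk},\quad\lambda_l\in\R.
\]
Put $\bd v_{jk}=(v_{jk},\ol{v_{kj}})$ and $\bd v_{10}=\bd e$. For $j+k\ge2$ and $n=j-k\ge0$ the equation is
\begin{equation}\label{rec}
H_{n\lambda}\bd v_{jk}=\bd F_{jk}+\delta_{n1}\lambda_kJ\bd e.
\end{equation}
Here $\bd F_{jk}=(F_{jk},\ol{F_{kj}})$ is $K$-invariant and is determined by lower orders. It consists of a Taylor coefficient of $N$ and of terms $n\lambda_lJ\bd v_{j-l,k-l}$ with $l\ge1$.

The induction hypothesis at order $m$ is as follows. The equations with $j+k\le m$ are solved. There is a \emph{leading index} $(j_*,k_*)$, with $j_*+k_*\le m$ and $1\le n_*:=j_*-k_*<1/\lambda$, such that
\[
\nu:=\frac{1-\kappa_{n_*}}{j_*+k_*}\quad\text{satisfies}\quad m\nu<q,
\]
and
\begin{equation}\label{ind}
\begin{aligned}
v_{j_*k_*}&=c_*e^{-\kappa_{n_*}x}+O_\alpha\ \text{ on }x>0,&&\text{with }c_*\ne0,\ \alpha>\kappa_{n_*},\\
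v_{jk}&=O_\alpha\ \text{ for the other }(j,k)\ne(0,0),&&\text{with }\alpha>\max\{0,1-(j+k)\nu\}.
\end{aligned}
\end{equation}
Here $\alpha$ may depend on $(j,k)$. Each $v_{jk}$ is real analytic in $b$ near $b_*$, in exponentially weighted spaces of any rate below the stated one. For $m=1$ this is Lemma \ref{spec}.

By \eqref{res}, $(m+1)\nu\ne q$. If $(m+1)\nu>q$ we stop, and call this \emph{Case B}.

Suppose $(m+1)\nu<q$. We have $|v_0|\sim e^{-|x|}$ and $v_{jk}/v_0=O_{-(j+k)\nu}$. Write $v=v_0(1+Y)$ and expand $|v|^{2\sigma}=\vp^{2\sigma}(1+Y)^\sigma(1+\ol Y)^\sigma$. The Taylor coefficients of $N$ of order $i$ are then $O_{q-i\nu}$. Hence, for $j+k=m+1$,
\[
\bd F_{jk}=O_\alpha\quad\text{for some }\alpha\text{ with }\max\{0,1-(m+1)\nu\}<\alpha<2\sigma.
\]
We solve \eqref{rec} in exponentially decaying functions by Lemma \ref{spec}.
\begin{itemize}
\item If $n=0$, the kernel of $L$ is $K$-odd, so $L$ is invertible on $K$-invariant functions.
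\item If $n=1$, we take $\lambda_k=-\langle\bd F_{jk},\bd e\rangle$, which is real by $K$-invariance, and we require $\langle J\bd v_{jk},\bd e\rangle=0$.
\item If $2\le n<1/\lambda$, then $H_{n\lambda}$ is invertible.
\item If $n\lambda>1$, then $H_{n\lambda}$ is injective and its range has codimension two. Fix a complement of the range at $b_*$. The component $o_{jk}(b)\in\C^2$ of $\bd F_{jk}$ in this complement is analytic in $b$, and \eqref{rec} is solvable exactly when $o_{jk}=0$.
\end{itemize}
If some $o_{jk}$ vanishes at $b_*$ but not identically near $b_*$, we discard $b_*$. Otherwise, if some $o_{jk}(b_*)\ne0$, we stop at order $m$ and call this \emph{Case A}. In the remaining case all $o_{jk}$ vanish identically, and order $m+1$ is solved analytically in $b$.

It remains to recover \eqref{ind}. The coefficients of $N'(v_0)$ are $O_{2\sigma}$, so each new coefficient satisfies $(\pt_x^2-1+n\lambda)v_{jk}=O_\alpha$, where now $n=j-k$ has either sign. By variation of constants, $v_{jk}$ obeys the second line of \eqref{ind} unless $n\lambda<1$ and $\kappa_n\le1-(m+1)\nu$. In that case $n\ge1$, the inequality is strict by \eqref{res}, and
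\[
v_{jk}=c_{jk}(b)e^{-\kappa_nx}+O_\alpha\quad\text{on }x>0,
\]
with $c_{jk}$ analytic. If some $c_{jk}$ vanishes at $b_*$ but not identically, we discard $b_*$. If all of them vanish identically, we keep the leading index. Otherwise the new leading index is the $(j,k)$ with the largest $n$ among those with $c_{jk}(b_*)\ne0$. This strictly increases $\nu$, and the new value satisfies $(m+1)\nu<1$. In both cases the hypothesis holds at order $m+1$.

Since $\nu\ge1-\kappa_1>0$, the process stops. Near a point discarded at order $m+1$, the construction up to that order is the same for all $b$, and nonzero analytic functions have isolated zeros. So the points discarded at a given order form a discrete set, and only countably many points are discarded in all.

\medskip
\emph{Step 2: the error of the polynomial.} Let $\Psi$ and $\Lambda$ be the polynomials obtained at the final order $m$. Put
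\[
R_0=\mathcal P(\Psi),\qquad x_*=\nu^{-1}\log(1/|\zeta|).
\]
For $i\nu<q$, let $T_i$ be the Taylor polynomial of $N(\Psi)$ of order $i$ in $(\zeta,\ol\zeta)$. For $\pt\in\{1,\pt_x,\pt_\theta,\pt_\theta^2\}$ we have
\begin{equation}\label{tay}
|\pt(N(\Psi)-T_i)|\ls
\begin{cases}
e^{-q|x|}(|\zeta|e^{\nu|x|})^{i+1},&|x|\le x_*,\\
e^{-qx_*}e^{-a(|x|-x_*)},&|x|\ge x_*.
\end{cases}
\end{equation}
Where $|\zeta|e^{\nu|x|}$ is small, this is Taylor's formula. Elsewhere $|x|\ge x_*-C$, and we estimate the two terms separately. There, by \eqref{ind}, $\Psi$ and its derivatives are $O(e^{-x_*}e^{-a(|x|-x_*)})$, and $N$ is a $C^2$ function of $(v,v')$, homogeneous of degree $q$. The terms of $T_i$ of order $i'$ are $O(e^{-qx_*}e^{-(q-i'\nu)(|x|-x_*)})$. This proves \eqref{tay}.

In Case A we put $\vr=|\zeta|^{m+1}$ and $R=R_0$. By \eqref{tay} with $i=m+1$,
\[
R=\sum_{j+k=m+1}\zeta^j\ol\zeta^kF_{jk}+O(|\zeta|^{m+1+a}e^{-a|x|}),
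\]
and this expansion may be differentiated once in $x$. One of the $\bd F_{jk}$ is not in the range of $H_{n\lambda}$, so it pairs nontrivially with a bounded solution. This gives the bounds in (ii) and (iii), and we go to Step 5 with $f=0$.

In Case B we put $\vr=e^{-qx_*}=|\zeta|^{q/\nu}$. Note that $q/\nu>3$. The difference $R_0-(N(\Psi)-T_m)$ comes from the product $\Lambda\pt_\theta\Psi$. It is $O(|\zeta|^{m+1}e^{-a|x|})$ and contains only harmonics $|n|\le m$. Since $(m+1)\nu>q$, we obtain
\begin{equation}\label{R0}
|\pt R_0|\ls\vr\,e^{-a||x|-x_*|},\qquad R_0^{[n]}=N(\Psi)^{[n]}\quad\text{for }|n|>m.
\end{equation}

\medskip
\emph{Step 3: moving the error to the origin in Case B.} The error $R_0$ sits near $\pm x_*$, and $x_*\to\infty$ as $\zeta\to0$. We remove it there by solving the free equation.

Let $G_n$ be the fundamental solution of $\pt_x^2+n\Lambda-1$ that decays at both ends if $n\Lambda<1$ and vanishes for $x>0$ if $n\Lambda>1$. By \eqref{res}, $n\Lambda$ stays away from $1$. Hence
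\[
(1+|n|)^{1/2}|G_n(x)|+|G_n'(x)|\ls\min\{1,e^{-2ax}\}.
\]
A derivative in $\Lambda$ costs a factor $(1+|n|)^{1/2}(1+|x|)$. Let $\chi$ be smooth, with $\chi=0$ for $x\le1$ and $\chi=1$ for $x\ge2$. For $x\ge0$ define
\[
f(x)=-\chi(x)\sum_{n\in\mathbb Z}\int_0^\infty G_n(x-y)R_0^{[n]}(y)\,dy,
\]
and use the reflected formula for $x\le0$. Then $R_0+(-i\Lambda\pt_\theta+\pt_x^2-1)f$ is supported in $[-2,2]$. Since $\sum(1+|n|)|R_0^{[n]}|\ls\sup_\theta(|R_0|+|\pt_\theta^2R_0|)$, \eqref{R0} gives
\begin{equation}\label{fb}
|f|+|f'|+|f''|\ls\vr\min\{1,e^{-a(|x|-x_*)}\}.
\end{equation}

The function $R_0$ is $C^2$ in $(b,\zeta)$ with values in an exponentially weighted $L^\infty$ space. So the first derivatives of $R_0^{[n]}$ in $(b,\zeta)$ are summable in $n$, with uniformly small tails. Therefore the series may be differentiated termwise, and $f$ is $C^1$ in $(b,\zeta)$ with values in a weighted $W^{1,\infty}$ space.

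Now put
\[
R=\mathcal P(\Psi+f)=\big[R_0+(-i\Lambda\pt_\theta+\pt_x^2-1)f\big]+\big[N(\Psi+f)-N(\Psi)\big].
\]
Both $\Psi$ and $f$ are $O(e^{-a|x|})$ with two derivatives. Hence \eqref{fb} gives $|R|+|R'|\ls\vr e^{-a|x|}$. Also $R$ is $C^1$ in $(b,\zeta)$ with values in a weighted $L^\infty$ space.

The correction does not change the radiating components. Indeed, fix $n$ and a bounded solution $\bd g$ of $H_{n\lambda}\bd g=0$. Then $(\vec R-\vec R_0)^{[n]}$ equals $-H_{n\lambda}\vec f^{\,[n]}$ plus terms coming from $(\Lambda-\lambda)f$ and from $N(\Psi+f)-N(\Psi)-N'(v_0)f$. The latter terms have $L^1$ norm $O(\vr|\zeta|(1+x_*))$. Thus
\begin{equation}\label{same}
\langle\vec R^{[n]},\bd g\rangle=\langle\vec R_0^{[n]},\bd g\rangle+o(\vr)\quad\text{as }\zeta\to0.
\end{equation}

\medskip
\emph{Step 4: the lower bound in Case B.} By rotation we may evaluate at $\zeta>0$. Let $c_0=\lim_{x\to\infty}e^xv_0(x)$, so that $c_0/|c_0|=e^{-i\vt(\infty)}$. By \eqref{ind}, as $|\zeta|\to0$,
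\[
e^{x_*}\Psi(x_*+X)\to c_0e^{-X}+c_*e^{in_*\theta}e^{-\kappa_{n_*}X}=v_\infty(n_*\theta,X)\quad\text{in }C^1_{\rm loc}.
\]
Take $n=\ell n_*$ with $\ell$ large, and put $\xi=\sqrt{n\lambda-1}$. By \eqref{R0}, $\vr^{-1}R_0^{[n]}(x_*+X)$ converges to the $\ell$-th Fourier coefficient of $N(v_\infty)$, and it is dominated by $Ce^{-a|X|}$ for $X\ge-x_*$. Moreover $KR_0^{[n]}=R_0^{[n]}$.

After the gauge transformation, the free Green functions at $\tau=n\lambda$ are $O(1/\xi)$. The Lippmann--Schwinger equation therefore gives bounded solutions $\bd g_\pm$, continuous in $b$, with the following behavior at each end of $\R$. The second component tends to zero. The first is asymptotic to
\[
e^{-i\Theta}\big(e^{\pm i\xi x}+c'e^{i\xi x}+c''e^{-i\xi x}\big),\quad\text{with constants }c',c''=O(1/\xi).
\]
Apply dominated convergence and Lemma \ref{rad}. The half-line $x>0$ contributes to $\vr^{-1}\langle\vec R_0^{[n]},\bd g_\pm\rangle$ the main term
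\[
-iC_0\ell^{-2\sigma-2}e^{i\alpha_\pm},\qquad\alpha_\pm=\sigma\vt(\infty)-\ell\theta_0\mp\xi(x_*+X_0).
\]
By $K$-invariance, the half-line $x<0$ contributes the complex conjugate. Hence
\[
\vr^{-1}\langle\vec R_0^{[n]},\bd g_\pm\rangle=2C_0\ell^{-2\sigma-2}(\sin\alpha_\pm+\epsilon_\ell)+o(1)\quad\text{as }\zeta\to0,
\]
where $\epsilon_\ell\to0$ as $\ell\to\infty$, uniformly in $x_*$.

The sum $\alpha_++\alpha_-=\arccos(-s)-2\ell\theta_0$ does not depend on $x_*$. At $b=b_*$, choose $\ell$ large with $2\ell\theta_0$ close to $2\pi\mathbb Z$. Then
\[
|\sin\alpha_+|+|\sin\alpha_-|\ge|\sin(\alpha_++\alpha_-)|\ge\tfrac12\sqrt{1-s_*^2}\ge4|\epsilon_\ell|.
\]
For this fixed $\ell$, the two limiting expressions are combinations of $e^{i\xi x_*}$ and $e^{-i\xi x_*}$ whose coefficients are continuous in $b$. The lower bound therefore persists for $b$ near $b_*$. With \eqref{same} we get $\sum_\pm|\langle\vec R^{[n]},\bd g_\pm\rangle|\gtrsim\vr$.

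\medskip
\emph{Step 5: conclusion.} For $\omega$ near $\omega^*$ put $\mu=\omega_0-\omega_1^2/4$, $b=\omega_1/(2\sqrt\mu)$ and
\[
\Phi_p(x)=\mu^{1/4\sigma}e^{i(\omega_1/2-b_*)x}(\Psi+f)(\sqrt\mu\,x),
\]
and replace $\Lambda$ by $\mu\Lambda$. Then (i) and (ii) hold. The rescaling, and the replacement of $\bd g_\pm(b)$ by $\bd g_\pm(b_*)$, change the pairings by $o(\vr)$ as $\omega\to\omega^*$. This gives (iii).

We prove (iv). The components of $\mathcal C$ Poisson commute, so (ii) gives $\pt_\theta\mathcal C(\Phi_p)=\Lambda^{-1}(\mathcal C'(\Phi_p),iR_p)=O(\vr)$. Let $\Psi_p$ be defined as $\Phi_p$ with $f$ omitted. By \eqref{fb} and the decay of $\mathcal C'(\Psi_p)$, we have $\mathcal C(\Phi_p)=\mathcal C(\Psi_p)+O(\vr)$.

Let $\widehat{\mathcal C}(\omega,|\zeta|^2)$ be the average of $\mathcal C(\Psi_p)$ over $\theta$. It is $C^2$ in $p$ and radial in $\zeta$. Hence it is $C^1$ in $(\omega,|\zeta|^2)$, and it has a $C^1$ extension to negative values of the last variable. At $(\omega^*,0)$ its last component has $\omega$-derivative $0$ and $|\zeta|^2$-derivative $\frac12\langle H\bd e,\bd e\rangle=\lambda/2$. The $\omega$-Jacobian of its first two components is $\det d''(\omega^*)\ne0$. This proves (iv).

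Finally, all bounds were uniform in $b$ near $b_*$, so the set of $s_*$ for which the conclusions hold is open.
\end{proof}

\section{Proof of Theorem \ref{mt}}\label{sec:prf}

Fix $b_*$ as in Proposition \ref{prof}. By (i) and (ii), $e^{4a|x|}\Phi_p$ and the weighted derivatives of $\Phi_p$ up to order three are bounded. Let $\mathcal Z$ be the real span of $iv_0$, $v_0'$ and the four derivatives $\pt_p\Phi$ at $p^*$. Then $L\mathcal Z\subset i\mathcal Z$. The form $(i\cdot,\cdot)$ is nondegenerate on $\mathcal Z$, because $\det d''\ne0$, $\langle J\bd e,\bd e\rangle\ne0$, and the internal mode is symplectically orthogonal to the generalized kernel.

Since $F_\sigma(s_*)<0$, the wave is stable \cite{LSS}. So, given a small $\delta$, every solution of \eqref{veq} that starts close enough to $v_0$ is global, and the implicit function theorem gives $C^1$ functions $\gamma,y,p$ with
\begin{gather*}
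v(t,x)=e^{i\gamma}(\Phi_p+\ve)(x-y),\qquad(i\ve,\psi)=0\ \text{ for }\psi\in\mathcal Z,\\
|p-p^*|+\|\ve\|_{H^1}\le\delta.
\end{gather*}
We shall fix a large number $A$, and then take $\delta$ small in terms of $A$. Constants implied by $\ls$ do not depend on $A$, $\delta$ or time. We use the norms
\[
\|\ve\|_-=\|e^{-2a|x|}\ve\|_{L^2},\qquad\|\ve\|_+=\|e^{-a|x|}(|\ve|+|\ve'|)\|_{L^2}.
\]

Put $D=(\dot\omega,\ \dot\zeta+i\Lambda\zeta,\ \dot\gamma-\beta_0,\ \dot y-\beta_1)$ and $\mathcal X(w)=-iS'(w)-i\dot\gamma w+\dot yw'$. Then
\begin{equation}\label{flow}
\pt_t(\Phi+\ve)=\mathcal X(\Phi+\ve),\qquad\pt_t\Phi=\mathcal X(\Phi)-iR+Z,
\end{equation}
where $Z$ is the linear combination of $\pt_p\Phi$, $i\Phi$ and $-\Phi'$ with coefficients $D$. Thus
\begin{equation}\label{eps}
\begin{gathered}
i\pt_t\ve=L\ve+G,\qquad G=-R-iZ+G_1,\\
G_1=\dot\gamma\ve+i\dot y\ve'-\big[N(\Phi+\ve)-N(\Phi)-N'(v_0)\ve\big].
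\end{gathered}
\end{equation}
We have pointwise
\begin{equation}\label{quad}
|N(\Phi+\ve)-N(\Phi)-N'(\Phi)\ve|\ls|\ve|^2+|\ve||\ve'|.
\end{equation}
Pair \eqref{eps} with $\psi\in\mathcal Z$. The terms $i\pt_t\ve$ and $L\ve$ drop out. Integrating by parts in the terms linear in $\ve'$, we find $|(G_1,\psi)|\ls(\delta+|D|)\|\ve\|_-$. By nondegeneracy,
\begin{equation}\label{mod}
|D|\ls\vr+\delta\|\ve\|_-,\qquad|G_1|\ls\delta(|\ve|+|\ve'|).
\end{equation}

The virial estimate needs a frame whose speed has bounded variation. The next lemma provides one.

\begin{lemma}\label{cons}
There is a locally Lipschitz function $\tilde\omega(t)\in\R^2$ such that
\[
|\tilde\omega-\omega|\ls\|\ve\|_-+\vr,\qquad|\dot{\tilde\omega}|\ls\|\ve\|_+^2+\vr^2.
\]
\end{lemma}

\begin{proof}
Let $\widetilde{\mathcal C}(t)=\mathcal C(\Phi)+(\mathcal C'(\Phi),\ve)$. The identity $(\mathcal C'(w),\mathcal X(w))=0$ holds for all $w\in H^2$. Differentiating it at $\Phi\in H^3$ gives
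\[
(\mathcal C'(\Phi),\mathcal X'(\Phi)\ve)+(\mathcal C''(\Phi)\mathcal X(\Phi),\ve)=0,
\]
first for $\ve\in H^2$ and then for $\ve\in H^1$ by density. Hence \eqref{flow} yields
\[
\frac d{dt}\widetilde{\mathcal C}=\big(\mathcal C'(\Phi),\,i[N(\Phi+\ve)-N(\Phi)-N'(\Phi)\ve]\big)+\big(\mathcal C''(\Phi)(Z-iR),\ve\big).
\]
By \eqref{quad} and \eqref{mod}, the right side is $O(\|\ve\|_+^2+\vr^2)$. By Proposition \ref{prof} (iv), the first two components of $\widehat{\mathcal C}^{-1}(\widetilde{\mathcal C})$ have the required properties.
\end{proof}

Put $k=(\tilde\omega_1-\omega_1^*)/2$. Then $k=O(\delta)$ and $|\dot y-2k|\ls\|\ve\|_-+\vr$. Define
\[
\tilde\ve=e^{-ikx}\ve,\qquad w=e^{-|x|/A}\tilde\ve,\qquad\Sigma^2=\|w'\|_{L^2}^2+\|\ve\|_-^2.
\]
We have $|w(x)|\ls(1+|x|^{1/2})\Sigma$. So, for $A\ge2/a$ and $\delta\le1/A$,
\begin{equation}\label{Sig}
\|\ve\|_++\|\ve'\|_{L^2(-2A,2A)}+A^{-1}\|\ve\|_{L^2(-2A,2A)}\ls\Sigma.
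\end{equation}
Below, $T>0$ is arbitrary.

\begin{lemma}\label{vir}
If $A$ is large and $\delta$ is small, then
\[
\int_0^T\Sigma^2\,dt\ls\int_0^T(\|\ve\|_-^2+\vr^2)\,dt+A\delta^2.
\]
\end{lemma}

\begin{proof}
Let $W=|\Phi+\ve|^{2\sigma}$. Since $|W-|\ve|^{2\sigma}|\ls|\Phi|$, \eqref{flow} gives
\[
i\pt_t\tilde\ve+\tilde\ve''+i(W+2k-\dot y)\tilde\ve'+\big(c(t)-\dot kx-(b_*+k)|\ve|^{2\sigma}\big)\tilde\ve+G_2=0,
\]
where $c(t)$ is real and $|G_2|\ls e^{-4a|x|}(|\ve|+\vr+|D|)$. Put
\[
\rho(x)=\int_0^xe^{-2|y|/A}\,dy,\qquad I=\Im\int\rho\,\ol{\tilde\ve}\,\tilde\ve'\,dx.
\]
Then $|I|\ls A\delta^2$, and
\begin{align*}
\dot I={}&2\|w'\|_{L^2}^2-\frac2A|\ve(0)|^2+\int(W+2k-\dot y)\Im(\ol ww')-\dot k\int\rho|\ve|^2\\
&+\frac{\sigma(b_*+k)}{\sigma+1}\int|\ve|^{2\sigma}|w|^2-(G_2,2\rho\tilde\ve'+\rho'\tilde\ve).
\end{align*}
This identity is justified by mollification, since $i\pt_t\ve+\ve''\in C_tL^2_x$.

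Following \cite{KMM}, write $|\ve|^{2\sigma}|w|^2=e^{2\sigma|x|/A}|w|^{2\sigma+2}$ and integrate by parts on each half-line. The boundary terms have a favorable sign, so $\int|\ve|^{2\sigma}|w|^2\ls A\int|\ve|^{2\sigma}|w||w'|$. By the Cauchy--Schwarz inequality,
\[
\int|\ve|^{2\sigma}(|w|^2+|w||w'|)\ls A^2\delta^{2\sigma}\|w'\|_{L^2}^2.
\]
The term with $2k-\dot y$ is $O(\delta\Sigma(\Sigma+\vr))$, because $\|w\|_{L^2}\le\delta$. The term with $\dot k$ is $O(A\delta^2(\Sigma^2+\vr^2))$ by Lemma \ref{cons}. Also $|\ve(0)|\ls\Sigma$.

The remaining terms come from $G_2$ and from $W-|\ve|^{2\sigma}$. Since $|\rho|\le|x|$, they are $O(\Sigma(\|\ve\|_-+\vr))$. Therefore $\dot I\ge\Sigma^2-C(\|\ve\|_-^2+\vr^2)$, and we integrate in time.
\end{proof}

\begin{lemma}\label{smo}
If $A$ is large and $\delta$ is small, then
\[
\int_0^T\Sigma^2\,dt\ls\int_0^T\vr^2\,dt+A\delta^2.
\]
\end{lemma}

\begin{proof}
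We claim that for $\eta,\tau_0>0$ there is $A_0$ such that
\begin{equation}\label{lap}
\|\bd f\|_-\le\eta\big(\|\bd f\|_++\|\bd f'\|_{L^2(-A_0,A_0)}\big)+A_0\|H_\tau\bd f\|_{L^2(-A_0,A_0)}
\end{equation}
whenever $|\tau|\le\tau_0$, $\bd f\in H^1$, and $\langle J\bd f,\vec\psi\rangle=0$ for all $\psi\in\mathcal Z$.

Otherwise there are counterexamples $(\bd f_j,\tau_j)$ with $A_0=j$ and $\|\bd f_j\|_-=1$. They are bounded in $\|\cdot\|_+$, so a subsequence converges in $\|\cdot\|_-$. The limit $\bd f\ne0$ satisfies $H_\tau\bd f=0$, $\bd f'\in L^2(\R)$, and the same orthogonality conditions. Since $\bd f'\in L^2$, the asymptotics of $\bd f$ contain no growing or oscillating mode. Thus $\bd f$ is bounded, and it lies in $L^2$ unless $\tau=\pm1$. By Lemma \ref{spec}, $\bd f$ is a complex linear combination of vectors $\vec\psi$ with $\psi\in\mathcal Z$. Nondegeneracy gives $\bd f=0$, a contradiction.

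Now let $\bd f(\tau)=\int_0^Te^{i\tau t}\vec\ve\,dt$ and $\bd G(\tau)=\int_0^Te^{i\tau t}\vec G\,dt$. By \eqref{eps},
\[
H_\tau\bd f=-\bd G+\big[ie^{i\tau t}J\vec\ve\,\big]_0^T,
\]
and the last term is $O(\delta)$ in $L^2_x$. Pairing this equation with $e^{-4a|x|}J\bd f$ gives
\[
\|\bd f\|_-^2\ls|\tau|^{-1}\|\bd f\|_+^2+\tau^{-2}(\|\bd G\|_-^2+\delta^2).
\]
We use this for $|\tau|\ge\tau_0:=\eta^{-2}$, and \eqref{lap} for $|\tau|\le\tau_0$. For $A\ge A_0$, \eqref{mod} and \eqref{Sig} give $\|G\|_-+\|G\|_{L^2(-A_0,A_0)}\ls\vr+A\delta\Sigma$. By Plancherel's theorem,
\[
\int_0^T\|\ve\|_-^2\,dt\le(C\eta^2+C_\eta A^2\delta^2)\int_0^T\Sigma^2\,dt+C_\eta\Big(\int_0^T\vr^2\,dt+\delta^2\Big).
\]
Insert this in Lemma \ref{vir}, with a small $\eta$ fixed independently of $A$.
\end{proof}

\begin{lemma}\label{fgr}
With $o(1)\to0$ as $\delta\to0$,
\[
\int_0^T\vr^2\,dt\ls\big(A^{-1/2}+C_A\,o(1)\big)\int_0^T(\Sigma^2+\vr^2)\,dt+C_A\delta^2.
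\]
\end{lemma}

\begin{proof}
Let $\bd g$ be one of $\bd g_\pm$. Let $\chi_A=\chi_1(\cdot/A)$, where $\chi_1\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. Put
\[
Y=\langle J\vec\ve,\chi_A\bd g\rangle,\qquad r(p)=\langle\vec R_p,\bd g\rangle,\qquad\Gamma=r^{[n]}.
\]
Then $|Y|\le C_A\Sigma$ and $|r|+|\Gamma|\ls\vr$. Since $R$ is $C^1$ and $R=O(|\zeta|^2)$, we also have $|\pt_pr|+|\pt_p\Gamma|=o(1)$. By \eqref{eps},
\[
i\dot Y=n\lambda Y+\langle\vec\ve,[H,\chi_A]\bd g\rangle+\langle\vec G,\chi_A\bd g\rangle.
\]
In the commutator we integrate by parts to remove the derivative from $\bd g$. By \eqref{Sig}, this term is $O(A^{-1/2}\Sigma)$.

For $\psi\in\mathcal Z$ we have $\langle J\vec\psi,\bd g\rangle=0$, because $\vec\psi$ is a sum of decaying generalized eigenvectors of $JH$ with eigenvalues $0,\pm\lambda$. So $Z$ contributes $O((\delta+e^{-aA})|D|)$. With \eqref{mod} we obtain
\[
i\dot Y=n\lambda Y-r+O\big((A^{-1/2}+C_A\delta)(\Sigma+\vr)\big),\qquad\dot\Gamma=-in\Lambda\Gamma+o(1)|D|.
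\]
The $\theta$-average of $\Re(\ol\Gamma r)$ is $|\Gamma|^2$. Hence $\Re(\ol\Gamma r)=|\Gamma|^2+\pt_\theta\Xi$, where $\Xi$ has zero average, $|\Xi|\ls\vr^2$ and $|\pt_p\Xi|=o(1)\vr$. Since $\Lambda-\lambda=O(\delta)$, it follows that
\[
\frac d{dt}\Big(\Re(i\ol\Gamma Y)-\frac\Xi\Lambda\Big)=-|\Gamma|^2+O\big((A^{-1/2}+C_A\,o(1))(\Sigma^2+\vr^2)\big).
\]
Integrate, sum over $\bd g_\pm$, and use Proposition \ref{prof} (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt}]
The statement on $z_0$ is part of Lemma \ref{spec}. Let $\mathcal E_\sigma$ be the exceptional set of Proposition \ref{prof}. Fix $A$ large and then $\delta$ small. Lemmas \ref{smo} and \ref{fgr} give
\[
\int_0^\infty(\Sigma^2+\vr^2)\,dt\le C_A\delta^2.
\]
By \eqref{eps} and \eqref{mod}, the functions $\|\ve\|_-^2$ and $\zeta$ have bounded time derivatives. Therefore $\|\ve\|_-\to0$ and $\zeta\to0$. As $\ve$ is bounded in $H^1$, it tends to $0$ weakly in $H^1$ and locally uniformly.

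By Lemma \ref{cons} and \eqref{Sig}, $\dot{\tilde\omega}$ is integrable and $\tilde\omega-\omega\to0$. So $\omega(t)$ has a limit $\omega^+$, and $\Phi_p\to e^{-ib_*x}\phi_{\omega^+}$ in $H^1$. By \eqref{mod}, $D\to0$.

Finally, put $\gamma_1=\omega_0^*t+b_*y+\gamma$ and $y_1=\omega_1^*t+y$. Then
\[
e^{-i\gamma_1}u(t,\cdot+y_1)=e^{ib_*x}(\Phi_p+\ve),\qquad(\dot\gamma_1,\dot y_1)=\omega+O(|D|)\to\omega^+.
\]
This proves asymptotic stability.
\end{proof}

\appendix
\section{Proof of Lemma \ref{spec}}\label{sec:spec}

\emph{Step 1: decoupling.} Put $h=\vp'/\vp=-BU\sinh2\sigma x$ and $T=\tanh\sigma x$. Direct computation gives
\begin{gather*}
h^2=1+2bU-U^2,\quad h'=2\sigma U(b-U),\quad U-b+ih=Be^{-2i\sigma\vt},\\
hT=(B-b)U-1,\qquad h/T=-(B+b)U-1.
\end{gather*}
Define
\[
P_\alpha^\pm=-\pt_x^2+1+2\alpha(\alpha b\pm\sigma B)U-\alpha(\alpha+2\sigma)U^2.
\]
For $\alpha=\sigma+1$ and for $\alpha=\sigma-1$, these identities yield
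\[
P_\alpha^+(\vp^\alpha\cosh\sigma x)=0,\qquad P_\alpha^-(\vp^\alpha\sinh\sigma x)=0.
\]
We write $L_e=P_{\sigma+1}^+$, $L_o=P_{\sigma+1}^-$, $M_e=P_{\sigma-1}^+$ and $M_o=P_{\sigma-1}^-$. Since
\[
N'(v_0)v=\vp^{2\sigma}\big\{iv'-bv+\sigma(U-b+ih)(v+e^{-2i\vt}\ol v)\big\},
\]
we find, for real $f$ and $g$,
\begin{equation}\label{gauge}
L\big(e^{-i\Theta}(f+ig)\big)=e^{-i\Theta}(L_of+iL_eg).
\end{equation}
Thus $\ker L$ has dimension two, as claimed, and $L_e\ge0$. Moreover, $\bd f=(e^{-i\Theta}(f+g),e^{i\Theta}(f-g))$ solves $H_\tau\bd f=0$ if and only if
\begin{equation}\label{Lsys}
L_of=\tau g,\qquad L_eg=\tau f.
\end{equation}
By symmetry it suffices to consider $\tau>0$.

\medskip
\emph{Step 2: a Darboux transformation.} Put $A_j=\pt_x-h_j$, where
\[
h_1=(\sigma+1)h+\sigma T,\qquad h_2=-(\sigma-1)h-\sigma T.
\]
Then $L_e=A_1^*A_1$ and $M_e=A_2A_2^*$. We claim that
\begin{equation}\label{dar}
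A_1L_oA_1^*=A_2^*M_oA_2.
\end{equation}
Let $V_L$ and $V_M$ be the potentials of $L_o$ and $M_o$. Up to multiplication operators, the two sides are
\[
\pt_x^4+\pt_x(3h_1'-h_1^2-V_L)\pt_x\quad\text{and}\quad\pt_x^4+\pt_x(-3h_2'-h_2^2-V_M)\pt_x.
\]
These agree, since
\[
-3(h_1+h_2)'+h_1^2-h_2^2=-6h'+4\sigma h(h+T)=4\sigma U(B-2b+2U)=V_M-V_L.
\]
Both sides of \eqref{dar} annihilate the positive function $\eta=\vp^{1-\sigma}/\cosh\sigma x$. Indeed, $A_2\eta=0$, and $A_1^*\eta=-2h\eta$ is a multiple of $\vp^{\sigma+1}\sinh\sigma x$. This proves \eqref{dar}.

If $(f,g)$ solves \eqref{Lsys}, then $G=A_2A_1g$ and $F=\tau^{-1}M_oG$ solve
\begin{equation}\label{Msys}
M_eF=\tau G,\qquad M_oG=\tau F.
\end{equation}
We recover $(f,g)$ from $\tau^3f=A_1^*A_2^*M_oG$ and $\tau g=L_of$. So this is a bijection between the four-dimensional solution spaces. All coefficients are bounded with their derivatives, so it preserves boundedness and exponential decay rates at each end.

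\medskip
\emph{Step 3: the borderline speed.} The operator $M_e$ has the positive growing solution $\chi_e=\vp^{\sigma-1}\cosh\sigma x$, so it is positive definite. For $M_o$, put $\chi=\vp^{\sigma-1}\sinh\sigma x$. The solution that decays at $+\infty$ is $f_o=\chi\int_x^\infty\chi^{-2}$. It is positive on $[0,\infty)$, and $f_o'(0)$ has the sign of the finite part of $\int_0^\infty\chi^{-2}$.

With $C=\cosh y$ and $r=1-1/\sigma\in(0,1/2)$, this finite part is a positive multiple of
\[
\mathcal J(s)=\frac1{(1-s)^r}\,\mathrm{p.f.}\!\int_0^\infty\!\frac{(C-s)^r}{C-1}\,dy
=\int_0^\infty\Big[\Big(1+\frac{C-1}{1-s}\Big)^r-1\Big]\frac{dy}{C-1}-1.
\]
The function $\mathcal J$ is strictly increasing and tends to $+\infty$ as $s\uparrow1$. At $s=-1$ the last expression is increasing in $r$ and vanishes for $r=1/2$, so $\mathcal J(-1)<0$. Hence $\mathcal J$ has exactly one zero $z_0$.

Let $J_l=\int_0^\infty(C-s)^{r-1-l}dy$. Then $F_\sigma=I_1^2-I_2^2$, with $I_1=(\sigma-1)J_0$ and $I_2=sJ_0-(1-s^2)J_1$. Integrating the $y$-derivatives of $(C-s)^{r-1}\coth(y/2)$ and $(C-s)^{r-1}\tanh(y/2)$, we obtain
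\[
I_1+I_2=\sigma(1-s)^r\mathcal J(s),\qquad I_1-I_2=\sigma\int_0^\infty\frac{(C-s)^r}{C+1}\,dy>0.
\]
So $F_\sigma(s)$ has the sign of $s-z_0$.

At $s=z_0$, the function $f_o(|x|)$ lies in $\ker M_o$. For $s<z_0$ it is a positive strict supersolution, so $M_o$ is positive definite. From now on $s<z_0$. Then $M_o$, like $M_e$, has an even positive solution $\chi_o\sim e^{|x|}$.

\medskip
\emph{Step 4: a comparison argument.} Let $(F,G)$ be a real solution of \eqref{Msys}, and put $\tilde G=-G$. Then
\begin{equation}\label{wr}
\big(\chi_e^2(F/\chi_e)'\big)'=\tau\chi_e\tilde G,\qquad\big(\chi_o^2(\tilde G/\chi_o)'\big)'=\tau\chi_oF.
\end{equation}
Consider the solution with $(F,\tilde G)\sim e^{-\sqrt{1+\tau}\,x}(1,1)$ at $+\infty$. The quantities $\chi_e^2(F/\chi_e)'$ and $\chi_o^2(\tilde G/\chi_o)'$ vanish at $+\infty$. By \eqref{wr}, they are negative on any half-line $(x_1,\infty)$ on which $F,\tilde G>0$. So $F/\chi_e$ and $\tilde G/\chi_o$ are positive and decreasing on all of $\R$, and $F$ is unbounded at $-\infty$.

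It follows that there is no $L^2$ solution for $\tau>1$. It also follows that an $L^2$ solution with $\tau<1$ contains the slow mode $e^{-\sqrt{1-\tau}\,x}$, which gives the asymptotics in (ii).

In the same way, if $(F,G)$ is even and $F(0)>0>G(0)$, then $F/\chi_e$ and $\tilde G/\chi_o$ increase on $(0,\infty)$. So every bounded even solution has $F(0)G(0)\ge0$.

\medskip
\emph{Step 5: the range $0<\tau\le1$.} Write $M_e=-\pt_x^2+1+W_e$ and $M_o=-\pt_x^2+1+W_o$, so that $W_e\ge W_o$. The function $\tilde\chi=\chi(\cosh\sigma x)^{-1/\sigma}$ is positive for $x>0$ and satisfies
\[
(M_o-1)\tilde\chi=\big[(\sigma+1)\operatorname{sech}^2\sigma x+2(\sigma-1)(B-b)U\big]\tilde\chi.
\]
By the ground state representation on each half-line,
\begin{equation}\label{hardy}
\int(f'^2+W_of^2)\ge(\sigma+1)\int f^2\operatorname{sech}^2\sigma x
\end{equation}
for all real bounded $f$ with $f'\in L^2$ and $f(0)=0$.

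Let $(F,G)\ne0$ be a real bounded solution of \eqref{Msys} that is even or odd. Then $F(0)G(0)\ge0$. After a change of sign, the positive parts $F_+$ and $G_+$ both vanish at $0$. The functions $F'$, $G'$ and $F-G$ decay exponentially, so we may test the two equations with $F_+$ and $G_+$. Since
\[
F_+(F-\tau G)+G_+(G-\tau F)\ge F_+^2+G_+^2-2\tau F_+G_+\ge0,
\]
we obtain
\[
\int(F_+'^2+W_eF_+^2)+\int(G_+'^2+W_oG_+^2)\le0.
\]
By \eqref{hardy}, $F_+=G_+=0$. By the strong maximum principle, $F$ and $G$ are strictly negative.

Thus all bounded solutions are even. For each $\tau$ they form a space of dimension at most one, since no nonzero real one has $F(0)=0$. Two bounded solutions with $\tau_1\ne\tau_2$ in $(0,1]$ would satisfy $\int(F_1G_2+G_1F_2)=0$, which their signs forbid. So nonzero bounded solutions exist for at most one $\tau\in(0,1]$.

To see that such a $\tau$ exists and is less than $1$, consider
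\[
\mathcal M_\tau=\begin{pmatrix}M_e&-\tau\\-\tau&M_o\end{pmatrix},
\]
whose essential spectrum is $[1-\tau,\infty)$. It is positive definite for $\tau=0$. For $\tau=1$ its form is negative on slowly varying pairs $F=G$, because
\[
\frac12\int(W_e+W_o)=\frac{(\sigma-1)^2}\sigma\int h'-(\sigma^2-1)\int U^2<0.
\]
Hence $\lambda=\max\{\tau\ge0:\mathcal M_\tau\ge0\}$ lies in $(0,1)$, and $\mathcal M_\lambda$ has a nontrivial kernel. This proves (i).

For the corresponding real solution of \eqref{Lsys}, we have $\langle J\bd f,\bd f\rangle=4(f,g)=4\lambda^{-1}(L_eg,g)>0$. The kernel of $H_\lambda$ is one-dimensional and $K$-invariant, so it has a generator $\bd e$ as in (ii).

Since $\langle J\bd e,\bd e\rangle\ne0$, the implicit function theorem shows that $\lambda$ and $\bd e$ are analytic in $b$, also in the weighted spaces. Finally, let $f_0$ span $\ker M_o$ at $s=z_0$. From $\mathcal M_\lambda\ge0$ we get
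\[
\lambda^2\|f_0\|_{L^2}^4\le(M_ef_0,f_0)(M_of_0,f_0)\to0\quad\text{as }s\uparrow z_0.
\]
This proves (iii). \qed

\section{Proof of Lemma \ref{rad}}\label{sec:rad}

The function $v_\infty$ has exactly one zero $(\theta_0,X_0)$ on the cylinder $(\R/2\pi\mathbb Z)\times\R$. Put $Y=(1-\kappa)(X-X_0)+i(\theta-\theta_0)$. Then
\[
v_\infty=c_0e^{-X}(1-e^Y),\qquad N(v_\infty)=e^{-qX}n(e^Y),
\]
where
\[
n(z)=|c_0|^{2\sigma}c_0\,|1-z|^{2\sigma}\big[-(i+b)(1-z)-i(1-\kappa)z\big].
\]
Subtract from $n$ its Taylor polynomial at $0$ in $(z,\ol z)$, consisting of the terms of degree less than $q/(1-\kappa)$. This changes only finitely many Fourier coefficients in $\theta$. Since $q/(1-\kappa)$ is not an integer and $\kappa>0$, the resulting function on the cylinder decays exponentially as $X\to\pm\infty$, with all its derivatives. It is smooth except at $Y=0$.

Hence, up to $O(\ell^{-\infty})$, we may replace $N(v_\infty)$ by $|Y|^{2\sigma}\psi(Y)$. Here $\psi$ is smooth, is supported near $0$, and satisfies
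\[
\psi(0)=-i(1-\kappa)|c_0|^{2\sigma}c_0e^{-qX_0}.
\]
Away from the origin, the Fourier transform of $|Y|^{2\sigma}$ on $\R^2$ is $C_\sigma|k|^{-2\sigma-2}$, where
\[
C_\sigma=4^{\sigma+1}\pi\,\frac{\Gamma(\sigma+1)}{\Gamma(-\sigma)}
\]
(see \cite{GS}). The constant $C_\sigma$ is real, and it is nonzero because $\sigma$ is not an integer. Convolving with the Schwartz function $\widehat\psi$, we see that the Fourier transform of $|Y|^{2\sigma}\psi$ is $C_\sigma\psi(0)|k|^{-2\sigma-2}+O(|k|^{-2\sigma-3})$ as $|k|\to\infty$.

We evaluate it at $k=(\xi/(1-\kappa),\ell)$, for which $|k|/\ell\to1$. The translation by $(\theta_0,X_0)$ produces the factor $e^{-i\ell\theta_0-i\xi X_0}$. This proves the lemma, with $C_0=(2\pi)^{-1}C_\sigma|c_0|^qe^{-qX_0}$. \qed

\end{document}
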